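# Superexponential torsion and the failure of Lusztig's character formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lusztig's character formula for a simple algebraic group $G$ of rank $n$ holds in all characteristics $p\ge c_G$. Williamson proved that $c_G$ grows at least exponentially in $n$. We prove that the growth is superexponential: the formula fails for *every* prime between twice the Coxeter number and $n^{\delta n}$, for an absolute constant $\delta>0$ and all large $n$. We also prove that every prime factor of $ag^M+b$ occurs as torsion in rank logarithmic in $a,b,g$ and the *exponent* $M$. Under a weak form of Cramér's conjecture, it follows that $c_G$ is doubly exponential, as is Fiebig's upper bound.

## 1. Introduction

Let $G$ be an almost simple, simply connected algebraic group of rank $n$ and Coxeter number $h$, over an algebraically closed field of characteristic $p$. Lusztig's conjecture [L1], in the form given in [L2, 7(b)], is a formula $[V_\lambda]=E^\infty_\lambda$ for the character of every simple $G$-module. It is true for large $p$ [AJS]. As in [L2], let $c_G$ be the least prime such that the formula holds for all $p\ge c_G$. This paper concerns the size of $c_G$.

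The known obstruction is torsion. Following [BT], let $T(p)$ be the least $N$ such that some Schubert variety in the flag variety of $GL_N(\mathbb C)$ has $p$-torsion in the stalks or costalks of its integral intersection cohomology complex. Equivalently, $T(p)$ is the least $N$ for which the $p$-canonical basis $({}^pb_w)_{w\in S_N}$ differs from the Kazhdan–Lusztig basis $(b_w)$.

### Previous results

* Fiebig [F] gave an explicit upper bound for $c_G$. It has size $\exp\exp O(n^3)$.
* Williamson [W1, W2], building on work with He [HW], proved that $c_G\ge\tau^n$ for some $\tau>1$ and all large $n$. The arithmetic step, joint with Kontorovich and McNamara, uses work of Bourgain and Kontorovich.
* For an arbitrary prime, the known bounds on $T(p)$ are linear in $p$, such as Polo's $T(p)\le 4p$.

To my knowledge these are the best orders of growth previously known. See [BT] for a recent account.

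### New results

All implied constants are absolute unless stated otherwise.

**Theorem A.** *As $p$ runs through all primes,* $\;T(p)=O(\log p/\log\log p)$.

**Theorem B.** *Let $a\ge1$, $g\ge2$, $M\ge1$ and $b$ be integers of absolute value at most $X$, with $ag^M+b\ne0$. Then every prime divisor $p$ of $ag^M+b$ satisfies $T(p)=O(\log X)$.*

For example, Mersenne primes satisfy $T(p)=O(\log\log p)$.

**Corollary C.** *There is $\delta>0$ such that the following hold for every $G$ of sufficiently large rank $n$.*

1. *Lusztig's formula fails for every prime $p$ with $2h\le p\le n^{\delta n}$. In particular $c_G>n^{\delta n}$.*
2. *It fails for every prime $p\ge 2h$ dividing a number as in Theorem B with $X\le e^{\delta n}$.*
3. *Suppose that for some $A$, the interval $[x,x+(\log x)^A]$ contains a prime for all large $x$. Then $c_G\ge\exp\exp(\delta' n)$ for large $n$, with $\delta'>0$ depending on $A$. If there are infinitely many Mersenne primes, such a bound holds for infinitely many $n$.*

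Only part 3 is conditional. I do not prove a doubly exponential lower bound for $c_G$ unconditionally. Part 2 reduces such a bound to a statement about prime factors of explicit integers.

Theorems A and B are optimal up to squaring:

**Proposition D.** *The product of all primes with $T(p)\le N$ is at most $\exp\exp O(N^2)$. Hence $T(p)\gg\sqrt{\log\log p}$ for all large primes, and $T(p)\gg\sqrt{\log p}$ for a set of primes of density one.*

Theorem A also bears on James's conjecture, which concerns $S_m$ for $m<p^2$. By [W1, §8], a torsion prime $p>\binom N2$ for $GL_N$ gives a counterexample for $m=p\binom N2$. So for every large $p$, that conjecture already fails for some $m=o(p\log^2p)$.

### Method

Williamson's examples are $1\times1$ intersection forms. We instead construct forms of exponential size whose determinants we can control. Sections 3 and 4 realise any product of nonnegative linear forms on $(\mathbb P^1)^m$ inside an intersection form, in rank linear in the number of terms. Section 5 allows $2\times2$ matrices as coefficients. Section 6 uses tensor products of these to build $2^k\times 2^k$ matrices from short descriptions. Section 7 chooses the determinants.

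The use of Euler classes comes from [W2]. Computing with top coefficients of products of linear forms is in the spirit of Valiant's work on the permanent [V].

## 2. Quoted results

**(F1)** (Soergel [S]; see also [W1, §§1, 7].) If $p\ge2h$ and Lusztig's formula holds for $G$, then ${}^pb_w=b_w$ for all Schubert varieties in the flag variety of the Langlands dual group.

Soergel's theorem concerns the original conjecture of [L1]. For $p\ge 2h$, that conjecture follows from the formula for restricted weights [K, §5], and hence from [L2, 7(b)].

If $n\ge9$, then $G$ is classical, and the flag variety of $GL_n$ is a Schubert variety for the dual group. So **the formula fails whenever $n\ge 9$, $p\ge2h$ and $T(p)\le n$.**

**(F2)** (Polo; see [W3, §1.5] and [BT, §3].) $T(p)\le4p$. We use this only to dispose of small primes.

**(F3)** ([JMW, §§3.1, 3.3, 4.1].) Let $\mathbf G=GL_N(\mathbb C)$, with upper and lower triangular subgroups $B$ and $B^-$. For parabolic subgroups $P^{(1)},\dots,P^{(r)}$ containing $B$, let
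$$\pi:Z=P^{(1)}\times_B\dots\times_BP^{(r)}/B\longrightarrow \mathbf G/B$$
be the multiplication map. For any field $\Bbbk$, the complex $\pi_*\Bbbk_Z$ is a direct sum of shifts of indecomposable parity sheaves $\mathcal E_y$. Its class in the Hecke algebra does not depend on $\Bbbk$.

Fix $x\in S_N$ and put $F=\pi^{-1}(xB)$ and $\tilde S=\pi^{-1}(B^-xB/B)$. The number of summands that are shifts of $\mathcal E_x$ equals the rank of the intersection form of $\tilde S$ on $H_*(F;\Bbbk)$.

Since $\pi$ is $B$-equivariant, it is transverse to $B^-xB/B$. So $\tilde S$ is smooth, and its normal bundle in $Z$ is trivial of rank $\ell(x)$ along $F$.

Suppose that $F$ is smooth, and let $e$ be the Euler class of its normal bundle in $\tilde S$. The intersection form is then $(\alpha,\beta)\mapsto\int_F\alpha\beta e$, whose rank is that of multiplication by $e$. If ${}^pb_y=b_y$ for all $y$, the multiplicities over $\mathbb F_p$ and $\mathbb Q$ agree. This gives:

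**Euler class criterion.** *If the cokernel of multiplication by $e$ on $H^*(F;\mathbb Z)$ has $p$-torsion, then $T(p)\le N$.*

## 3. Wirings

Divide $\{1,\dots,N\}$ into intervals, called *cables*, and let $L\subset\mathbf G$ be the corresponding block diagonal subgroup.

A *wiring* is a sequence of $r$ steps applied to the list $(1,\dots,N)$. Step $j$ picks the entries in two adjacent positions $i_j,i_j+1$, which are said to *meet*. It either exchanges them (a *crossing*) or leaves them in place (a *touch*). We require:

* **(W1)** Two entries meet at most once, and entries of the same cable never meet.
* **(W2)** In the final list, each cable occupies consecutive positions.

Let $a_j,b_j$ be the entries in positions $i_j,i_j+1$ just after step $j$.

The variety $F=L/(L\cap B)$ is a product of flag varieties, one for each cable. Let $\mathcal L_1,\dots,\mathcal L_N$ be its tautological line bundles and put $z_a=c_1(\mathcal L_a)$. The sum of the $\mathcal L_a$ over a cable is trivial in $K$-theory.

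**Lemma 1.** *Let $e=\prod_j(z_{b_j}-z_{a_j})$, the product over the touches of a wiring. If the cokernel of $e$ on $H^*(F;\mathbb Z)$ has $p$-torsion, then $T(p)\le N$.*

*Proof.* Let the final list be $(u(1),\dots,u(N))$, and regard permutations as permutation matrices. By (W2), $u^{-1}Lu$ is the Levi factor of a parabolic subgroup $Q\supset B$. By (W1), $u$ is minimal in its coset $uW_Q$, and $\ell(u)$ is the number of crossings.

Let $P_i$ be the minimal parabolic subgroup of $s_i$, and consider the Bott–Samelson map
$$f:Y=P_{i_1}\times_B\dots\times_BP_{i_r}/B\longrightarrow \mathbf G/Q.$$
Put $\sigma_j=s_{i_j}$ for a crossing and $\sigma_j=1$ for a touch, and let $y_0=[\sigma_1,\dots,\sigma_r]$. Write $E_{ab}$ for the matrix units. Replacing $\sigma_j$ by $\sigma_j(1+t_jE_{i_j+1,i_j})$ gives a chart around $y_0$, in which $f$ is
$$(t_1,\dots,t_r)\longmapsto(1+t_1E_{b_1a_1})\cdots(1+t_rE_{b_ra_r})\,uQ.$$

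The tangent space of $\mathbf G/Q$ at $uQ$ has as a basis the $E_{ba}$ such that $a,b$ lie in different cables and $a$ precedes $b$ in the final list. By (W1), the $E_{b_ja_j}$ are distinct members of this basis. So $df$ is injective at $y_0$.

The image of $f$ is therefore a Schubert variety of dimension $r$. This forces $s_{i_1}\cdots s_{i_r}$ to be a reduced word for a minimal coset representative, so $f$ is birational onto its image. Schubert varieties are normal, so the fibres of $f$ are connected by Zariski's main theorem. As $y_0$ is isolated in its fibre,
$$f^{-1}(uQ)=\{y_0\}.$$

Let $P=LB$, so that $P\times_BY=L\times_{L\cap B}Y$. Since $L$ fixes $uQ$, the fibre of $P\times_BY\to\mathbf G/Q$ over $uQ$ is $L\times_{L\cap B}\{y_0\}=F$. Its normal bundle $L\times_{L\cap B}T_{y_0}Y$ is filtered by the line bundles $\mathcal L_{b_j}\otimes\mathcal L_{a_j}^{-1}$, for $1\le j\le r$.

For two cables, either no entries cross, or every entry of one crosses every entry of the other exactly once. In the second case these crossings contribute $(\sum_b\mathcal L_b)(\sum_a\mathcal L_a^{-1})$, with each sum running over a cable. So in $K$-theory the crossings together contribute a trivial bundle of rank $\ell(u)$.

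Now apply (F3) to
$$Z=P\times_BP_{i_1}\times_B\dots\times_BP_{i_r}\times_BQ/B=(P\times_BY)\times_{\mathbf G/Q}\mathbf G/B$$
and $x=uw_Q$, where $w_Q$ is the longest element of $W_Q$. The fibre is again $F$. Passing to $Z$ adds a trivial bundle of rank $\ell(w_Q)$ to its normal bundle. Passing to $\tilde S$ removes a trivial bundle of rank $\ell(x)=\ell(u)+\ell(w_Q)$.

Thus the normal bundle of $F$ in $\tilde S$ has the class of $\bigoplus_{\text{touches}}\mathcal L_{b_j}\otimes\mathcal L_{a_j}^{-1}$. Its Euler class is $e$, and the criterion applies. ∎

*Example.* Take four cables of size two, so $F=(\mathbb P^1)^4$. Let cables 1, 2 touch and cables 3, 4 touch. Exchange cables 2 and 3. Then let 1, 3 touch and 2, 4 touch. In terms of the hyperplane classes,
$$e=(x_1+x_2)(x_3+x_4)(x_1+x_3)(x_2+x_4)=2x_1x_2x_3x_4.$$
This recovers the known bound $T(2)\le8$.

## 4. Products of linear forms

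Fix $p$ and put $R=\mathbb Z_{(p)}$ and $R_m=R[x_1,\dots,x_m]/(x_1^2,\dots,x_m^2)$.

For maps $\phi,\psi$ between free modules of finite rank over a commutative ring $S$, write $\phi\prec\psi$ if $\psi=\phi\oplus\phi'$ in suitable bases of its source and target. This relation is transitive. It is preserved by tensor products over $S$, and by restriction of scalars to a ring over which $S$ is free of finite rank. If $\phi\prec\psi$ over $R$ and $\operatorname{coker}\phi$ has torsion, then so does $\operatorname{coker}\psi$.

We identify an element of a finite free $S$-algebra with multiplication by that element.

**Lemma 2.** *Let $x,x_1,\dots,x_d\in S$ have square zero.*

*(a) For $f(y)\in S[y]/(y^2)$, we have $f(x)\prec(x+y)f(y)$.*

*(b) If $d!$ is invertible in $S$, then $x_1+\dots+x_d\prec\prod_i(t+x_i)$, where the product lies in $S[t]/(t^d)$.*

*Proof.* (a) Since $(x+y)(y-x)=0$, we have $(x+y)f(y)=(x+y)f(x)$. The matrix of $x+y$ is $\left(\begin{smallmatrix}x&0\\1&x\end{smallmatrix}\right)$, which is equivalent to $1\oplus0$.

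(b) In the basis $1,t,\dots,t^{d-1}$, each matrix entry is zero or an elementary symmetric function $e_k(x_1,\dots,x_d)$ with $k\ge1$, and $e_1$ occurs. Since $e_k=e_1^k/k!$, row and column operations clear the row and column of an entry $e_1$. ∎

**Proposition 3.** *Let $\ell_1,\dots,\ell_r\in R_m$ be nonempty sums of variables, with repetitions allowed. Let $s$ be $m$ plus the total number of terms. If the cokernel of $\ell_1\cdots\ell_r$ on $R_m$ has torsion, then $T(p)=O(s)$.*

*Proof.* First remove repetitions. Replace each occurrence of a variable $x$ by a new variable $y$ of square zero, and append the factor $x+y$. By Lemma 2(a) the torsion persists, and $s$ grows by a bounded factor. So we may assume that $\ell_j$ is a sum of $d_j$ distinct variables. By (F2) we may also assume $p>s$.

Take the following cables:

* $A_i$ of size 2, for each variable $x_i$;
* $C_{ij}$ of size 2, whenever $x_i$ occurs in $\ell_j$;
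* $D_j$ of size $d_j$, for each $j$.

Then $N=O(s)$. Let $\mathrm{row}_i$ list the $C_{ij}$ in decreasing order of $j$, and let $\mathrm{col}_j$ list the $C_{ij}$ in increasing order of $i$. The initial order is
$$A_1,\mathrm{row}_1,\ A_2,\mathrm{row}_2,\ \dots,\ A_m,\mathrm{row}_m,\ D_1,\dots,D_r.$$

Adjacent cables are exchanged by crossing each entry of one with each entry of the other once. Adjacent cables touch through the last entry of the left cable and the first entry of the right cable. The wiring has three phases.

1. In each $\mathrm{row}_i$, move the first, second, third, … cable in turn to the left end of the row, and let it touch $A_i$. Each pair of cables in the row is exchanged once, and the row ends in increasing order of $j$.
2. Exchanging only pairs that are out of order, rearrange the cables into
$$A_1,\dots,A_m,\ \mathrm{col}_1,D_1,\ \dots,\ \mathrm{col}_r,D_r.$$
3. In each $\mathrm{col}_j$, move the last, second last, … cable in turn to the right end of the column, and let it touch $D_j$.

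Phase 1 involves only the pairs $(A_i,C_{ij})$ and pairs in a common row. Phase 3 involves only the pairs $(C_{ij},D_j)$ and pairs in a common column. All these pairs are in the same order before and after phase 2, so they do not meet in that phase. Thus (W1) and (W2) hold.

Let $x_i$ and $y_{ij}$ be the classes $z_a$ of the last entries of $A_i$ and $C_{ij}$. The first entry of $C_{ij}$ has class $-y_{ij}$. Let $-t_j$ be the class of the first entry of $D_j$. By Leray–Hirsch, $H^*(F;R)$ is free over
$$R[x_i,y_{ij},t_j]/(x_i^2,\,y_{ij}^2,\,t_j^{d_j}),$$
and
$$e=\prod_{(i,j)}(x_i+y_{ij})(y_{ij}+t_j).$$

Lemma 2(a) gives $\prod_{(i,j)}(x_i+t_j)\prec e$. Lemma 2(b), applied to each $j$ and tensored over $R_m$, gives $\ell_1\cdots\ell_r\prec\prod_{(i,j)}(x_i+t_j)$. Lemma 1 completes the proof. ∎

## 5. Matrix coefficients

Put
$$E_0=\begin{pmatrix}1&0\\0&0\end{pmatrix},\quad E_1=\begin{pmatrix}0&0\\0&1\end{pmatrix},\quad E_2=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad \mathcal U=\{7I\pm E_0,\ 7I\pm E_1,\ 7I\pm E_2\}.$$

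A *factor* is either a nonempty sum of variables (a scalar factor) or a nonempty sum of terms $Ux_i$ with $U\in\mathcal U$ (a matrix factor). All variables have square zero. The *size* of a list of factors is its total number of terms.

**Proposition 4.** *Let $\phi_1,\dots,\phi_m$ be factors in $x_1,\dots,x_m$, of total size $s$. Define the integer matrix $H$ by*
$$\phi_1\otimes\dots\otimes\phi_m=x_1\cdots x_m\,H.$$
*If $\det H\ne0$, then every prime divisor $p$ of $\det H$ satisfies $T(p)=O(s)$.*

If there are $k$ matrix factors, then $H$ is a $2^k\times2^k$ matrix.

*Proof.* By (F2), assume $p>3$. We will simulate each matrix factor by three scalar factors.

*Step 1: a computation on $\mathbb P^1\times\mathbb P^1\times\mathbb P^2$.* Let $\mathcal B=R[a,b,t]/(a^2,b^2,t^3)$, and let $\int$ extract the coefficient of $abt^2$. Put
$$\lambda_1=a+t,\qquad\lambda_2=b+t,\qquad\lambda_3=a+b+t.$$
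Let $g_j$ be the product of the two $\lambda$'s other than $\lambda_j$. Then
$$g_3=ab+at+bt+t^2,\qquad g_1=g_3+bt,\qquad g_2=g_3+at,$$
$$\lambda_1\lambda_2\lambda_3=3abt+2at^2+2bt^2.$$

Put $v_1=\frac34(a+b)-t$ and $v_2=a-b$. Then
$$\int v_i\lambda_1\lambda_2\lambda_3=0,\qquad\int a\lambda_1\lambda_2\lambda_3=2,$$
$$v_1^2=\tfrac98ab-\tfrac32(at+bt)+t^2,\qquad v_1v_2=bt-at,\qquad v_2^2=-2ab.$$
Hence $\left(\int v_iv_{i'}g_j\right)_{i,i'}=-2q_j$, where
$$q_1=\begin{pmatrix}19/16&1/2\\1/2&1\end{pmatrix},\quad q_2=\begin{pmatrix}19/16&-1/2\\-1/2&1\end{pmatrix},\quad q_3=\begin{pmatrix}7/16&0\\0&1\end{pmatrix}.$$

In the basis $q_1,q_2,q_3$ we have the coordinates
$$24I=(9,9,6),\quad 24E_0=(16,16,-32),\quad 24E_1=(-7,-7,38),\quad 24E_2=(24,-24,0).$$
So $24U$ has positive integer coordinates for each $U\in\mathcal U$. Any matrix factor $\phi$ therefore satisfies
$$24\phi=\xi_1q_1+\xi_2q_2+\xi_3q_3,$$
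where the $\xi_j$ are sums of variables, with $O(1)$ terms for each term of $\phi$.

*Step 2: isolating $\phi$.* Put $f=\prod_{j=1}^3(\lambda_j+\xi_j)\in R_m\otimes\mathcal B$. Since $\int$ defines a perfect pairing on $\mathcal B$, multiplication by $f$ is equivalent over $R_m$ to the Gram matrix of
$$\langle\alpha,\beta\rangle=\int\alpha\beta f\in R_m.$$
Give every variable degree 1. For homogeneous $\alpha,\beta$, the element $\langle\alpha,\beta\rangle$ has degree $\deg\alpha+\deg\beta-1$.

Use the basis of $\mathcal B$ consisting of $1,a,v_1,v_2$ and the monomials of degree at least 2. We have $\langle1,1\rangle=\langle1,v_i\rangle=0$ and $\langle1,a\rangle=2$. So the form is unimodular on the span of $1$ and $a$, and this span splits off orthogonally.

Projecting the other basis vectors to the orthogonal complement preserves their degrees. It replaces $v_i$ by $v_i-\frac12\langle v_i,a\rangle\cdot1$, which does not change $\langle v_i,v_{i'}\rangle$.

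Let $\psi$ be the Gram matrix of the complement, so that $\psi\prec f$. Its block on $v_1,v_2$ is $-2\sum_j\xi_jq_j=-48\phi$. All its other entries have degree at least 2.

*Step 3: the tensor product.* Use a separate copy of $\mathcal B$ for each of the $k$ matrix factors $\phi_i$, obtaining $\psi_i\prec f_i$. For scalar factors put $\psi_i=f_i=\phi_i$.

Every entry of every $\psi_i$ has positive degree, and $R_m$ vanishes above degree $m$. So only entries of degree one survive in the $m$-fold tensor product:
$$\psi_1\otimes\dots\otimes\psi_m=x_1\cdots x_m\,\big((-48)^kH\oplus0\big).$$
Over $R$, multiplication by $x_1\cdots x_m$ is equivalent to $1\oplus0$, and $48$ is a unit. Hence $H\prec f_1\cdots f_m$ over $R$, where the product acts on $R_m\otimes\mathcal B^{\otimes k}$.

Finally, substitute $t=t'+t''$ in each copy of $\mathcal B$, with $t'^2=t''^2=0$. As an $R[t]$-module,
$$R[t',t'']/(t'^2,t''^2)\cong R[t]/(t^3)\oplus R\,(t'-t'').$$
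So $H$ is a summand of a product of sums of square-zero variables, with $m+4k$ variables and $O(s)$ terms. The cokernel of $H$ over $R$ has torsion, and Proposition 3 applies. ∎

## 6. Building large matrices

A *system* is a list of $m-1$ factors in $m$ variables. If $\Phi$ is their tensor product, the *value* of a variable $x$ is the integer matrix $V(x)$ defined by
$$x\,\Phi=x_1\cdots x_m\,V(x).$$
The empty system in one variable has the value $1$. Appending $x$ as a last factor, Proposition 4 gives:

$(*)$ *If $V$ is a value of a system of size $s$, and $p\mid\det V\neq0$, then $T(p)=O(s+1)$.*

**Lemma 5.** *A system can be extended in the following ways.*

*(a) At cost $O(1)$ in size, we can adjoin the sum of two values as a new value, keeping all old values.*

*(b) Let $V_1,\dots,V_r$ be values, with repetitions allowed. Let $U_1,\dots,U_r\in\mathcal U$ and put $U=\sum_jU_j$. At cost $O(r)$, we obtain a system having the values*
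$$V_l\otimes(U-2U_l)+\sum_{j=1}^rV_j\otimes U_j\qquad(1\le l\le r).$$

*Proof.* (a) Adjoin a variable $y$ and the factor $y+x+x'$. The old values are unchanged, and $y$ has value $V(x)+V(x')$.

(b) Let $V_j=V(x_{i_j})$. Adjoin variables $w_0,\dots,w_r$, the $r$ scalar factors $w_0+w_j+x_{i_j}$, and the matrix factor $\sum_{i=1}^rU_iw_i$.

We compute the value of $w_l$ for $l\ge 1$. For degree reasons, exactly one new scalar factor, say the $j$th, must contribute its old variable. Suppose the matrix factor contributes $U_iw_i$. The coefficient of $w_0\cdots w_r$ in
$$w_lw_i\prod_{j'\ne j}(w_0+w_{j'})$$
is $1$ if exactly one of $l,i$ equals $j$, and is $0$ otherwise. So the value of $w_l$ is
$$\sum_{i\ne l}V_l\otimes U_i+\sum_{j\ne l}V_j\otimes U_j,$$
as claimed. ∎

Let $H$ be a $2^k\times2^k$ integer matrix, and let $\|H\|$ be the largest absolute value of an entry. For $0\le i\le k$, cut $H$ into $4^{k-i}$ square *blocks* of size $2^i$. Let $\mathcal A_i$ be the set of distinct matrices that occur, and put $\omega_i=|\mathcal A_i|$.

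**Theorem 6.** *Suppose that all blocks of $H$, of all sizes, are symmetric. Let $c\ge16$ be an integer with*
$$c>\|H\|\prod_{i=0}^{k-1}252\,\omega_i.$$
*Then every prime divisor $p$ of $\det(cI+H)$ satisfies*
$$T(p)=O\Big(\omega_1+\dots+\omega_k+\log c+\omega_0\frac{\log c}{\log\log c}\Big).$$

*Proof.* Put $\kappa_i=21(12\omega_i-1)$, $\kappa=\kappa_0\cdots\kappa_{k-1}$ and $\gamma_i=c\,\kappa_0\cdots\kappa_{i-1}/\kappa$. By induction on $i$, we construct a system whose values include
$$4^i\kappa\,(\gamma_iI\pm A)\qquad\text{for all }A\in\mathcal A_i\text{ and both signs.}$$

*The case $i=0$.* We need the integers $c\pm\kappa A$, which lie in $[1,2c]$. We use Lemma 5(a) and Yao's addition chains [Y].

First produce all powers of 2 up to $2c$ by doubling. Let $\beta$ be a power of 2 with $\sqrt{\log c}\le\beta<2\sqrt{\log c}$. Write a required integer in base $\beta$ as $\sum_jn_j\beta^j$. It equals $\sum_{d=1}^{\beta-1}\sigma_d$, where
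$$\sigma_d=\sum_{j:\,n_j\ge d}\beta^j.$$
The nonzero numbers among $\sigma_{\beta-1},\dots,\sigma_1$ can be produced successively, with at most one addition per digit in total.

So each required integer costs $O(\beta+\log c/\log\beta)$. The total cost is $O(\log c+\omega_0\log c/\log\log c)$.

*The inductive step.* Write $\nu=4^i\kappa$, $\gamma=\gamma_i$ and $\omega=\omega_i$. Apply Lemma 5(b) with the $12\omega$ indices
$$j=(A,E,\epsilon,\epsilon')\in\mathcal A_i\times\{E_0,E_1,E_2\}\times\{\pm1\}^2,$$
taking $V_j=\nu(\gamma I+\epsilon A)$ and $U_j=7I+\epsilon'E$. Then $U=84\omega I$ and $\sum_jV_j\otimes U_j=84\omega\nu\gamma I$. The new values are
$$\nu\Big[(\gamma I+\epsilon A)\otimes\big((84\omega-14)I-2\epsilon'E\big)+84\omega\gamma I\Big].$$

Fix $A$ and $E$, and add the two values with $\epsilon\epsilon'=\mp1$. The terms containing only one of the two signs cancel, leaving
$$4\nu\big[(84\omega-7)\gamma I\pm A\otimes E\big].$$

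Identify $A\otimes E$ with the block matrix $(E_{uv}A)_{u,v}$. Since all blocks of $H$ are symmetric, each $A'\in\mathcal A_{i+1}$ has the form
$$A'=\begin{pmatrix}A_0&A_2\\A_2&A_1\end{pmatrix}=A_0\otimes E_0+A_1\otimes E_1+A_2\otimes E_2,\qquad A_0,A_1,A_2\in\mathcal A_i.$$
Adding three values gives $4\nu(\kappa_i\gamma I\pm A')$, as required. The step costs $O(\omega_i+\omega_{i+1})$.

At $i=k$ we obtain the value $4^k\kappa(cI+H)$. It is nonsingular because $c>2^k\|H\|$. Now apply $(*)$. ∎

## 7. Choosing the determinant

A *run* of a sequence is a maximal interval on which it is constant.

**Lemma 7.** *Let $J$ be a symmetric tridiagonal matrix indexed by $0,\dots,2^k-1$. Suppose the sequence of pairs $(J_{jj},J_{j,j+1})$ has at most $\rho$ runs, where the last off-diagonal entry is taken to be $0$. After a simultaneous permutation of rows and columns, all blocks are symmetric and $\omega_i\le5\rho$ for all $i$.*

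*Proof.* Use the reflected Gray code, defined by $g_0(0)=0$ and
$$g_{i+1}(j)=\begin{cases}g_i(j),&0\le j<2^i,\\2^i+g_i(2^{i+1}-1-j),&2^i\le j<2^{i+1}.\end{cases}$$
Two properties follow by induction.

* Consecutive values of $g_k$ differ in exactly one binary digit.
* The map $g_k$ sends each dyadic interval of length $2^i$ onto a dyadic interval. Up to translation, it does so by $g_i$ or by $g_i$ preceded by reversal.

Define $H$ by $H_{g_k(j),g_k(j')}=J_{jj'}$, and consider its blocks of size $2^i$.

The diagonal blocks are symmetric. Those coming from an interval inside a single run are determined by the run and the orientation. At most $\rho-1$ intervals are not inside a run. This gives at most $3\rho-1$ distinct diagonal blocks.

An off-diagonal block has at most one nonzero entry. That entry is some $J_{j,j+1}$, where $j$ and $j+1$ are endpoints of adjacent intervals. The numbers $g_k(j)$ and $g_k(j+1)$ differ in a high digit, so their last $i$ digits agree. The entry therefore lies on the diagonal of the block, at position $g_i(0)$ or $g_i(2^i-1)$. So these blocks are symmetric, and there are at most $2\rho+1$ distinct ones. ∎

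**Proposition 8.** *Let $1\le m\le2^k$, and let $K,D,d_0,\dots,d_m$ be positive integers. Suppose that the sequence $(d_i)$ has at most $\rho$ runs, that $|d_i-D|\le D/K$ for all $i$, and that $K\ge(10^4\rho)^{k+1}$. Put $\Lambda=\log(K^2D^3)$. Then every prime divisor $p$ of $\sum_{i=0}^md_iK^{2i}$ satisfies*
$$T(p)=O\big(k\rho+\Lambda+\rho\Lambda/\log\Lambda\big).$$

*Proof.* Let $\Gamma$ be the matrix of the quadratic form in $t_1,\dots,t_m$ given by
$$\sum_{i=0}^m\frac{(K\eta_{i+1}-\eta_i)^2}{d_i},$$
where $\eta_0=\eta_{m+1}=0$ and $\eta_i=d_{i-1}d_it_i$ for $1\le i\le m$. It is tridiagonal with integer entries
$$\Gamma_{ii}=d_{i-1}d_i(K^2d_i+d_{i-1}),\qquad\Gamma_{i,i+1}=-Kd_{i-1}d_id_{i+1}.$$

Consider the $m+1$ linear forms $K\eta_{i+1}-\eta_i$ in $\eta_1,\dots,\eta_m$. Omitting the one with index $i$ leaves determinant $\pm K^i$. The Cauchy–Binet formula gives
$$\det\Gamma=\frac{\prod_{i=1}^m(d_{i-1}d_i)^2}{d_0\cdots d_m}\ \sum_{i=0}^md_iK^{2i}.$$
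The first factor is an integer, so $p\mid\det\Gamma$.

Put $c=K^2D^3$, and let $J$ be $\Gamma-cI$ padded with zeros to size $2^k$. Then $\det(cI+J)=c^{2^k-m}\det\Gamma$. The bound on $|d_i-D|$ gives
$$|\Gamma_{ii}-c|\le(7K+8)D^3,\qquad|\Gamma_{i,i+1}|\le8KD^3.$$
Hence $\|J\|\le11c/K$.

The pair $(\Gamma_{ii},\Gamma_{i,i+1})$ depends on three consecutive $d$'s. Allowing for the last row and the padding, the sequence of pairs of $J$ has at most $3\rho$ runs. Lemma 7 gives $\omega_i\le15\rho$. Since $K>11(3780\rho)^k$, Theorem 6 applies and gives the stated bound. ∎

**Proof of Theorem A.** Let $p$ be large, and put
$$m=\lceil\sqrt{\log p}\,\rceil,\quad K=2^m,\quad D=K^3,\quad \rho=m+1,\quad k=\lceil\log_2m\rceil.$$
Let each $d_i$ range over the integers in $[D,D+K^2)$. The sum $\sum_{i=0}^md_iK^{2i}$ then ranges over $K^{2(m+1)}>p$ consecutive integers, so we can choose it divisible by $p$.

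We have $|d_i-D|\le D/K$. For large $m$ we also have $(10^4\rho)^{k+1}=\exp O(\log^2m)\le K$. Since $\Lambda=11m\log2$, Proposition 8 gives
$$T(p)=O(m^2/\log m)=O(\log p/\log\log p).\qquad∎$$

**Proof of Theorem B.** Put $k=\lceil\log_2X\rceil$. Let $K=g^t$ be the least power of $g$ with $K\ge(2\cdot10^4)^{k+1}$. Then $X\le K\le X^{O(1)}$.

If $M<6t$, then $p\le X^{O(1)}$ and Theorem A suffices.

Otherwise write $M=2t(m+1)+r$ with $2t\le r<4t$, so that $1\le m\le2^k$. Put
$$D_0=ag^r,\qquad D=K^2D_0,\qquad d_0=D+b,\qquad d_1=\dots=d_m=D-D_0.$$
Since $|b|\le K^2\le D_0$, we have $|d_i-D|\le D_0\le D/K$. The sum telescopes:
$$\sum_{i=0}^md_iK^{2i}=D_0K^{2m+2}+b=ag^M+b.$$
Apply Proposition 8 with $\rho=2$ and $\Lambda=O(\log X)$. ∎

**Proof of Corollary C.** Choose $\delta$ small and $n$ large. Theorem A gives $T(p)\le n$ for all $p\le n^{\delta n}$. Theorem B gives $T(p)\le n$ for the primes in part 2. So parts 1 and 2 follow from (F1).

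For part 3 we may assume $A\ge1$. Put $M=\lfloor e^{\delta n/A}\rfloor$. By hypothesis there is a prime $2^M+b$ with $0\le b\le M^A\le e^{\delta n}$, and part 2 gives $c_G>2^M$. For a Mersenne prime $2^M-1$, apply part 2 with $n=\lceil\delta^{-1}\log M\rceil$. ∎

## 8. Proof of Proposition D

This is a determinant estimate in the spirit of [F]. Call an integer *small* if its absolute value is at most $\exp\exp O(N^2)$.

Fix a reduced word $s_{j_1}\cdots s_{j_\ell}$ for each $w\in S_N$. Let $\mathcal O=\mathbb Z[x_1,\dots,x_N]$, and consider the graded Bott–Samelson module
$$M_w=\mathbb Z\otimes_{\mathcal O^{s_{j_1}}}\mathcal O\otimes\dots\otimes_{\mathcal O^{s_{j_\ell}}}\mathcal O.$$

We use two facts from [S] and [W1, §§2–4]. Let $\Bbbk$ be algebraically closed, of characteristic $0$ or $p>N$.

* The graded multiplicities of the indecomposable summands of $M_w\otimes\Bbbk$ are the coefficients of $b_{s_{j_1}}\cdots b_{s_{j_\ell}}$ in the Kazhdan–Lusztig or $p$-canonical basis, respectively.
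* These multiplicities are the ranks over $\Bbbk$ of fixed integer matrices. So they can only decrease in characteristic $p$.

Tensoring over $\mathcal O^{s_j}$ doubles the rank of a module. If the variables act on the old module by matrices $X_i$, then, using the basis $1,x_j$, they act on the new one by block matrices. Each block is, up to sign, one of $0$, $I$, $X_i$, $X_j+X_{j+1}$ or $X_jX_{j+1}$. Since $\ell\le N^2$, the module $M=\bigoplus_wM_w$ has rank $\exp O(N^2)$, and the variables act on it with small entries.

The degree zero endomorphisms of $M$ are therefore the solutions of a linear system of size $\exp O(N^2)$ with small coefficients. By Cramer's rule, there are a small integer $\Delta_1\ne0$ and solutions $f_1,\dots,f_r$ with small entries that form a basis of $\operatorname{End}(M\otimes\Bbbk)$ whenever $\Delta_1\ne0$ in $\Bbbk$. Let $\Delta_2$ be a nonzero minor of maximal size of the matrix $(\operatorname{tr}f_if_j)$. It is also small.

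The dimension of $\operatorname{End}(M\otimes\Bbbk)$ modulo its radical is the sum of the squares of the multiplicities. This dimension is at least the rank of the trace form, with equality in characteristic $0$.

Now let $p\nmid N!\,\Delta_1\Delta_2$. Then the sum of squares in characteristic $p$ is at least that in characteristic $0$, so no multiplicity decreases. By induction on length, ${}^pb_w=b_w$ for all $w$.

Thus every prime with $T(p)\le N$ divides the small integer $N!\,\Delta_1\Delta_2$. This proves the first assertion and the bound $T(p)\gg\sqrt{\log\log p}$.

It also shows that at most $\exp O(N^2)$ primes have $T(p)\le N$. Taking $N$ to be a small multiple of $\sqrt{\log x}$, we see that all but $O(\sqrt x)$ primes $p\le x$ satisfy $T(p)\gg\sqrt{\log x}$. ∎

## References

[AJS] H. H. Andersen, J. C. Jantzen, W. Soergel, *Representations of quantum groups at a $p$th root of unity and of semisimple groups in characteristic $p$: independence of $p$*, Astérisque 220 (1994).

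[BT] J. Baine, D. Tubbenhauer, *Torsion proliferation*, arXiv:2609.31781.

[F] P. Fiebig, *An upper bound on the exceptional characteristics for Lusztig's character formula*, J. reine angew. Math. 673 (2012), 1–31.

[HW] X. He, G. Williamson, *Soergel calculus and Schubert calculus*, Bull. Inst. Math. Acad. Sin. (N.S.) 13 (2018).

[JMW] D. Juteau, C. Mautner, G. Williamson, *Parity sheaves*, J. Amer. Math. Soc. 27 (2014), 1169–1212.

[K] S. Kato, *On the Kazhdan–Lusztig polynomials for affine Weyl groups*, Adv. Math. 55 (1985), 103–130.

[L1] G. Lusztig, *Some problems in the representation theory of finite Chevalley groups*, Proc. Sympos. Pure Math. 37 (1980), 313–317.

[L2] G. Lusztig, *On the character of certain irreducible modular representations*, Represent. Theory 19 (2015), 3–8; arXiv:1407.5346.

[S] W. Soergel, *On the relation between intersection cohomology and representation theory in positive characteristic*, J. Pure Appl. Algebra 152 (2000), 311–335.

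[V] L. G. Valiant, *Completeness classes in algebra*, Proc. 11th ACM Symposium on Theory of Computing (1979), 249–261.

[W1] G. Williamson, *Schubert calculus and torsion explosion*, with a joint appendix with A. Kontorovich and P. J. McNamara, J. Amer. Math. Soc. 30 (2017), 1023–1046.

[W2] G. Williamson, *On torsion in the intersection cohomology of Schubert varieties*, J. Algebra 475 (2017), 207–228.

[W3] G. Williamson, *Parity sheaves and the Hecke category*, Proc. International Congress of Mathematicians 2018, Vol. I.

[Y] A. C. Yao, *On the evaluation of powers*, SIAM J. Comput. 5 (1976), 100–103.
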